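\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbf{R}}
\newcommand{\pf}{\noindent \emph{Proof:} }
\newcommand{\done}{$\Box$\vspace{4mm}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Scattering or resolution into zero energy bubbles for the mass critical
nonlinear Schr\"odinger equation with arbitrary mass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent \textbf{Abstract:} We extend Dodson's scattering theorem for the focusing, mass critical nonlinear Schr\"odinger equation to a dichotomy that holds for every $u_0 \in L^2(\R^d)$, $d \geq 1$, with no assumption of size, symmetry or regularity. Either the solution scatters, or on a sequence of time intervals it equals a finite sum of decoupled bubbles, up to an error that tends to zero in the scattering norm. Each bubble is a global solution that is bounded in $H^1$, has zero energy, and has a precompact orbit modulo dilations and translations. No such bubble exists below the mass of the ground state, which gives Dodson's theorem.

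\section{Introduction}

The subject of this paper is the focusing, mass critical problem
\begin{equation}\label{nls}
i u_t + \Delta u = -F(u), \qquad F(u) = |u|^{4/d}u, \qquad u(0) = u_0 \in L^2(\R^d).
\end{equation}
Put $q = \frac{2(d+2)}{d}$. A solution on an interval $I$ lies in $C_t L^2_x \cap L^q_{t,x}$ on compact subintervals and satisfies Duhamel's formula. Its scattering size, mass, energy and momentum are
$$S_I(u) = \int_I \int |u|^q, \quad M(u) = \int |u|^2, \quad E(u) = \int \frac{|\nabla u|^2}{2} - \frac{|u|^q}{q}, \quad P(u) = \im \int \bar u \nabla u.$$
Let $G$ be the group of maps $gf(x) = e^{i\theta} \lambda^{-d/2} e^{i \xi_0 \cdot x} f(\frac{x - x_0}{\lambda})$. We call $\lambda$, $x_0$, $\xi_0$ the scale, position and frequency of $g$. For $g \in G$ and $t_0 \in \R$, the map
$$T_{g,t_0} W(t,x) = e^{i\theta} \lambda^{-d/2} e^{i \xi_0 \cdot x - i |\xi_0|^2 (t - t_0)}\, W\Big(\frac{t - t_0}{\lambda^2}, \frac{x - x_0 - 2\xi_0 (t - t_0)}{\lambda}\Big)$$
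is a symmetry of $(\ref{nls})$ and preserves the norms of $L^\infty_t L^2_x$ and $L^q_{t,x}$.

\begin{theorem}\label{local}
Each $u_0 \in L^2$ has a unique maximal solution, defined on an open interval $(T_-, T_+)$. It conserves mass, and on compact subintervals it depends continuously on $u_0$ in $C_t L^2_x \cap L^q_{t,x}$. One has $S_{[0,T_+)}(u) < \infty$ if and only if $u$ scatters forward, that is, $T_+ = \infty$ and $e^{-it\Delta}u(t)$ converges in $L^2$ as $t \to \infty$. There is $\eta_0 > 0$ such that $M(u) < \eta_0$ implies $S_{\R}(u) < \infty$. If $u_0 \in H^1$, then $u \in C((T_-,T_+); H^1)$ and $E$, $P$ are conserved.
\end{theorem}

\pf See \cite{CW}, \cite{Caz}. \done

Let $Q$ be the ground state, the positive radial $H^1$ solution of $\Delta Q + Q^{1 + 4/d} = Q$. The sharp Gagliardo--Nirenberg inequality of \cite{W} reads
\begin{equation}\label{gn}
E(f) \geq \frac12 \Big(1 - \Big(\frac{M(f)}{M(Q)}\Big)^{2/d}\Big) \| \nabla f \|_2^2.
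\end{equation}

\begin{theorem}\label{dodson}
If $M(u_0) < M(Q)$, then the solution is global and scatters in both time directions.
\end{theorem}

\pf See \cite{D1}, and \cite{KTV}, \cite{KVZ} for radial data. \done

At the mass $M(Q)$, the solutions that do not scatter forward are the images of $e^{it}Q$ under the symmetries, including the pseudoconformal one. This was proved in \cite{M} for finite time blowup in $H^1$, and in \cite{D6} for $L^2$ data and $d \leq 15$. For mass slightly above $M(Q)$, Fan \cite{Fan} under a symmetry assumption, and Dodson \cite{D5} in general, proved that a solution which does not scatter converges weakly to $Q$ modulo $G$ along a sequence of times. These results build on the work of Merle and Rapha\"el, see \cite{MR}. For arbitrary mass, Kwak and Kwon \cite{KK} proved that a solution which blows up at time $T$ concentrates mass $M(Q)$ at a scale $o(\sqrt{T - t})$ along a sequence of times.

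We remove the restriction on the mass, and we describe the whole solution rather than one weak limit of it.

\begin{definition}\label{bubble}
A \emph{bubble} is a nonzero solution $U \in C(\R; H^1)$ of $(\ref{nls})$ with $E(U) = 0$ and $P(U) = 0$, for which there are a bounded function $N(t) > 0$ and a function $x(t)$ such that
$$\big\{ N(t)^{-d/2}\, U\big(t, x(t) + \cdot / N(t)\big) : t \in \R \big\}$$
is bounded in $H^1$ and precompact in $L^2$.
\end{definition}

The standing wave $e^{it}Q$ is a bubble, and so are the excited standing waves. By $(\ref{gn})$, every bubble has mass at least $M(Q)$. A bubble has infinite scattering size in both directions. Otherwise $\|U(t)\|_q$, and so $\|\nabla U(t)\|_2$, would tend to zero along a sequence of times, and the scattering state would vanish.

\begin{theorem}\label{main}
Let $d \geq 1$ and $M < \infty$. Let $u_n$ be solutions of $(\ref{nls})$ on compact intervals $I_n$, with $M(u_n) \leq M$ and $S_{I_n}(u_n) \to \infty$. After passing to a subsequence, there are $\nu \geq 1$ bubbles $U^1, \dots, U^\nu$, times $t_n \in I_n$, and elements $g_n^j \in G$ with a common scale $\lambda_n$, positions $x_n^j$ and frequencies $\xi_n^j$, with the following properties.\vspace{2mm}

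1. $\sum_j M(U^j) \leq M$. In particular $\nu \leq M / M(Q)$.

2. $\lambda_n^{-1} |x_n^i - x_n^j| + \lambda_n |\xi_n^i - \xi_n^j| \to \infty$ for $i \neq j$.

3. $(g_n^j)^{-1} u_n(t_n) \rightharpoonup U^j(0)$ in $L^2$ for each $j$.

4. For every $R$, the interval $I_n(R) = [t_n - R\lambda_n^2, t_n + R\lambda_n^2]$ lies in $I_n$ for large $n$, and
\begin{equation}\label{resolution}
\lim_{n \to \infty} \Big\| u_n - \sum_{j=1}^{\nu} T_{g_n^j, t_n} U^j \Big\|_{L^q_{t,x}(I_n(R) \times \R^d)} = 0.
\end{equation}
\end{theorem}

\begin{corollary}\label{single}
Let $u_0 \in L^2(\R^d)$ be arbitrary. Either $u$ scatters forward, or the conclusions of theorem $\ref{main}$ hold with $u_n = u$, $M = M(u)$, and times $t_n \to T_+$. In the second case $\lambda_n^2 = o(T_+ - t_n)$ if $T_+ < \infty$, and $\lambda_n^2 = o(t_n)$ if $T_+ = \infty$.
\end{corollary}

\begin{corollary}\label{uniform}
For all $M, R, \epsilon > 0$ there is $C$ with the following property. If $M(u) \leq M$ and $S_I(u) \geq C$, then there is an interval $J \subset I$ with $S_J(u) \geq R$ on which $u$ is within $\epsilon$, in $L^q_{t,x}$, of a sum of images of bubbles under the symmetries, of total mass at most $M$.
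\end{corollary}

When $M < M(Q)$ there is no bubble, and corollary $\ref{single}$ is theorem $\ref{dodson}$. The corollary also contains the result of \cite{KK} quoted above. We use neither result in the proof.\vspace{4mm}

\noindent \textbf{Remark:} Theorem $\ref{main}$ falls short of the soliton resolution conjecture in three ways. We do not prove that the bubbles are standing waves, or even that $N(t)$ is bounded below. The decomposition holds along a sequence of times. Finally, the remainder is small in the scattering norm and not in $L^2$. It contains the radiation, and it may contain structures at scales much larger than $\lambda_n$.\vspace{4mm}

\noindent \textbf{Outline of the Proof.} Compact solutions were extracted from minimal counterexamples in \cite{KM}, \cite{TVZ}, and from general bounded solutions in \cite{DKM}, \cite{Fan}. To capture all the bubbles at once we minimize a different quantity. We regard $u$ as a solution of the linear equation with potential $|u|^{4/d}$. We then look for the least mass of a solution of this linear equation that reproduces $u$ in $L^q_{t,x}$ on long intervals. Minimizers split into finitely many almost periodic solutions with a common frequency scale $N(t)$. As in \cite{KTV}, one can arrange that $N(t)$ is bounded or self-similar.

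Next we prove a long time estimate in the spirit of \cite{D2}. It is formulated for first differences of the solution, which gives a short proof in every dimension and reaches $H^1$ directly. For $d \leq 2$ it relies on a bilinear virial identity of the type found in \cite{PV}. A related use of that identity, with norms that are uniform under translations, appears in \cite{Wa}.

Self-similar solutions were first excluded at arbitrary mass in \cite{KK}. We give a short argument with the same two tools, the pseudoconformal symmetry and the Carleman inequality of \cite{IK}. For bounded $N(t)$ we use the frequency localized interaction Morawetz estimate of \cite{D1}, with a simpler weight and a closed formula in place of its smoothing algorithm. The idea that this estimate yields a limit of nonpositive energy is due to \cite{Fan} and \cite{D5}.\vspace{4mm}

\noindent \textbf{Outline of the Paper:} Linear tools are collected in $\S 2$, and $\S 3$ contains the reduction to almost periodic solutions. The long time estimate is proved in $\S 4$. It is applied in $\S 5$ when $\int N(t)^3 dt$ converges and in $\S 6$ when this integral diverges. Theorem $\ref{main}$ is proved in $\S 7$.

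\section{The Linear Schr\"odinger Equation}

Fix a radial $\varphi \in C_c^\infty$, $0 \leq \varphi \leq 1$, equal to $1$ on $|\zeta| \leq 1$ and supported in $|\zeta| \leq 2$. Put $P_{\leq \ell} = \varphi(D/\ell)$ and $P_{>\ell} = 1 - P_{\leq \ell}$.\vspace{4mm}

\noindent \textbf{Strichartz and smoothing estimates.} If $(i\partial_t + \Delta)v = h$, then
$$\|v\|_{L^\infty_t L^2_x \cap L^q_{t,x}} \lesssim \|v(t_0)\|_2 + \|h\|_{L^1_t L^2_x + L^{q'}_{t,x}}.$$
For $d \geq 3$ one may add $L^2_t L_x^{2d/(d-2)}$ on the left and its dual on the right \cite{KT}. For any ball $B_r$ of radius $r$ we have the local smoothing estimate \cite{CS}
\begin{equation}\label{smoothing}
\|e^{it\Delta} f\|_{L^2(\R \times B_r)}^2 \lesssim r \, \||\nabla|^{-1/2} f\|_2^2.
\end{equation}
The Christ--Kiselev lemma \cite{ChK} lets us pass from an untruncated Duhamel integral to the retarded one when the input time exponent is smaller than the output time exponent.

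Let $p = \frac{d+2}{2}$ and let $V \in L^p_{t,x}$ be real. The flow of $(i\partial_t + \Delta + V)v = 0$ is unitary. Subdividing time shows that it satisfies the Strichartz estimate, with a constant depending on $\|V\|_p$. Applying this to $v - e^{i(t - t_0)\Delta}v(t_0)$ gives, for $t_0 \in I$,
\begin{equation}\label{compare}
\|v\|_{L^q(I \times \R^d)} \leq C(\|V\|_{L^p(I \times \R^d)}) \, \|e^{i(t - t_0)\Delta} v(t_0)\|_{L^q(I \times \R^d)}.
\end{equation}

\begin{lemma}\label{weakpot}
Let $V_n \rightharpoonup V$ weakly in $L^p(\R^{1+d})$, with $V_n$ real. Let $W_n$, $W$ solve the linear equations with potentials $V_n$, $V$ and the same datum $\phi \in L^2$ at $t = 0$. Then $W_n \to W$ in $L^\infty_t L^2_x \cap L^q_{t,x}$.
\end{lemma}

\pf Let $z_n$ solve $(i\partial_t + \Delta)z_n = (V - V_n)W$ with $z_n(0) = 0$. Then $W_n - W - z_n$ solves the equation with potential $V_n$ and source $-V_n z_n$. So it suffices to show that $z_n \to 0$. By density in $L^q$ we may replace $W$ by a continuous function of compact support.

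The map $f \mapsto \bar W e^{it\Delta} f$ is compact from $L^2$ to $L^2_{t,x}$, by local smoothing and the Aubin--Lions lemma. It is bounded into $L^q$, so it is compact into $L^{q/2} = L^{p'}$. By duality, $\int_I e^{-is\Delta}(V - V_n)W \, ds \to 0$ in $L^2$ for each interval $I$.

Partition $\R$ into finitely many intervals $I_k$, with $0$ as an endpoint, such that $\|W\|_{L^q(I_k)} \leq \epsilon$. On $I_k$, $z_n$ is a free wave of mass $o(1)$ plus a term of size $O(a_k)$, where $a_k = \|(V - V_n)W\|_{L^{q'}(I_k)}$. Since $a_k \lesssim \epsilon$ and $\sum a_k^{q'} \lesssim 1$, we have $\sum a_k^q \lesssim \epsilon^{q - q'}$. Let $n \to \infty$ and then $\epsilon \to 0$. \done

\noindent \textbf{Profile decomposition.} A sequence $g_n$ leaves every compact subset of $G$ if and only if $g_n \to 0$ in the weak operator topology. In particular $G$ acts properly on $L^2 \setminus \{0\}$. Two sequences of symmetries $T_n$, $T_n'$ are \emph{orthogonal} if $T_n^{-1} T_n'$ leaves every compact set, and we use the same word for sequences in $G$. For orthogonal sequences,
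\begin{equation}\label{orth}
\|(T_n W)(T_n' W')\|_{L^{q/2}_{t,x}} \to 0 \qquad \text{for all } W, W' \in L^q_{t,x},
\end{equation}
as one checks for bounded functions of compact support.

\begin{theorem}\label{profile}
Let $f_n$ be bounded in $L^2$. Along a subsequence there are $\phi^j \in L^2$ and pairwise orthogonal $T_n^j$ such that $f_n^j = (T_n^j e^{it\Delta}\phi^j)(0)$ satisfy $\langle f_n, f_n^j \rangle \to M(\phi^j)$, $\langle f_n^i, f_n^j \rangle \to 0$ for $i \neq j$, and
$$\lim_{l \to \infty} \limsup_{n \to \infty} \Big\| e^{it\Delta} \Big(f_n - \sum_{j \leq l} f_n^j\Big) \Big\|_{L^q_{t,x}} = 0.$$
\end{theorem}

\pf See \cite{MV}, \cite{CK}, \cite{BV}. \done

\noindent \textbf{Carleman inequality.} Let $\varpi$ be smooth and concave, with $\varpi(r) = r$ for $r \leq 1$ and $\varpi$ constant for $r \geq 2$. Put $\varpi_\lambda(r) = \lambda \varpi(r/\lambda)$.

\begin{theorem}\label{carleman}
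Let $f \in C([0,1]; L^2)$ with $f(0) = f(1) = 0$ and $h = (i\partial_t + \Delta)f \in L^1_t L^2_x + L^{q'}_{t,x}$. For $\beta \geq 0$ and $\lambda \geq \lambda_0(\beta)$,
$$\|e^{\beta \varpi_\lambda(x_1)} f\|_{L^q_{t,x}} \leq C \|e^{\beta \varpi_\lambda(x_1)} h\|_{L^1_t L^2_x + L^{q'}_{t,x}},$$
where $C$ does not depend on $\beta$ or $\lambda$.
\end{theorem}

\pf This is a special case of theorem 2.1 of \cite{IK}. $\Box$

\section{Reduction to almost periodic solutions}

Fix a sequence of solutions as in theorem $\ref{main}$. A \emph{triple} $(u, J, v)$ consists of a member $u$ of this sequence, a compact subinterval $J$ of its domain, and a solution $v$ of
\begin{equation}\label{linear}
(i\partial_t + \Delta + |u|^{4/d})v = 0 \qquad \text{on } J.
\end{equation}
A sequence of triples $(u_n, J_n, v_n)$ is \emph{admissible} if $S_{J_n}(u_n) \to \infty$ and $\|u_n - v_n\|_{L^q(J_n \times \R^d)} \to 0$. Here $u_n$ denotes the member used in the $n$-th triple. Its index in the original sequence necessarily tends to infinity.

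Let $m_0$ be the infimum of $\liminf M(v_n)$ over admissible sequences. The choice $v_n = u_n$ shows that $m_0 \leq M$. By the definition of $m_0$, for every $c > 0$ there are $B, \epsilon > 0$ such that all triples satisfy
\begin{equation}\label{minimal}
M(v) \leq m_0 - c, \quad S_J(u) \geq B \quad \Longrightarrow \quad \|u - v\|_{L^q(J \times \R^d)} \geq \epsilon.
\end{equation}
A \emph{minimizing sequence} is an admissible sequence with $M(v_n) \to m_0$, together with times $t_n \in J_n$ such that the scattering size of $u_n$ on each side of $t_n$ in $J_n$ tends to infinity. Minimizing sequences exist by a diagonal argument.

\begin{lemma}\label{split}
Every minimizing sequence has a subsequence along which
\begin{equation}\label{limit}
\Big\| v_n(t_n) - \sum_{j=1}^{\nu} g_n^j \phi^j \Big\|_2 \to 0,
\end{equation}
where $\nu \geq 1$, $\phi^j \neq 0$, and the $g_n^j$ are pairwise orthogonal with a common scale $\lambda_n$.

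Whenever this holds, $M(\phi^j) \geq \eta_0$ and $\sum_j M(\phi^j) = m_0$. The solutions $U^j$ of $(\ref{nls})$ with data $\phi^j$ all have the same maximal interval $I$. Along a subsequence, for each compact interval $I' \subset I$, the interval $t_n + \lambda_n^2 I'$ eventually lies in $J_n$, $u_n$ has bounded scattering size on it, and on it
\begin{equation}\label{evolve}
v_n - \sum_j T_{g_n^j, t_n} U^j \to 0 \qquad \text{in } L^\infty_t L^2_x \cap L^q_{t,x}.
\end{equation}
\end{lemma}

\pf We may take $t_n = 0$. For an integer $A \geq 1$ and large $n$, let $J_n^A = [a_n^A, b_n^A] \subset J_n$ be the interval on which $u_n$ has scattering size $A$ on each side of $0$. Apply theorem $\ref{profile}$ to $f_n = v_n(0)$, discard the zero profiles, and let $v_n^j$ solve $(\ref{linear})$ with datum $f_n^j$. By $(\ref{compare})$,
\begin{equation}\label{sum}
\lim_{l \to \infty} \limsup_{n \to \infty} \Big\| u_n - \sum_{j \leq l} v_n^j \Big\|_{L^q(J_n^A \times \R^d)} = 0.
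\end{equation}
So there is at least one profile. Applying $(\ref{minimal})$ to $\sum_{j \leq l} v_n^j$ shows that $\sum_j M(\phi^j) = m_0$.

The mass of $v_n - v_n^j$ tends to $m_0 - M(\phi^j)$. By $(\ref{minimal})$ there are an integer $B_j$ and $\epsilon_j > 0$ such that
\begin{equation}\label{visible}
\liminf_{n \to \infty} \|v_n^j\|_{L^q(J_n' \times \R^d)} \geq \epsilon_j \quad \text{whenever } J_n' \subset J_n, \ S_{J_n'}(u_n) \geq B_j.
\end{equation}
Suppose the time translation of $T_n^j$, measured in its own scale, tends to $\pm\infty$. Then $e^{it\Delta} f_n^j \to 0$ in $L^q$ on one of the half lines $\pm t > 0$, contradicting $(\ref{compare})$ and $(\ref{visible})$. After passing to a subsequence and modifying $\phi^j$, we may therefore take $T_n^j = T_{g_n^j, 0}$. Let $\lambda_n^j$ be its scale.

Apply lemma $\ref{weakpot}$ to the potentials $1_{J_n^A} |u_n|^{4/d}$, viewed in the frame $T_n^j$. Along a diagonal subsequence we obtain $W^{j,A} \in L^q(\R^{1+d})$ with
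\begin{equation}\label{frame}
v_n^j - T_n^j W^{j,A} \to 0 \qquad \text{in } L^\infty_t L^2_x \cap L^q_{t,x} \text{ on } J_n^A.
\end{equation}
Let $A \geq B_j$. Using $(\ref{visible})$ on $[0, b_n^A]$ shows that $b_n^A / (\lambda_n^j)^2$ stays away from $0$. Using it on $[b_n^A, b_n^{A + B_j}]$, together with $(\ref{frame})$ for $A + B_j$, shows that this ratio is bounded. The same holds for $|a_n^A|$. Hence any two of the scales are comparable. After a further subsequence and a dilation of each $\phi^j$, they are equal. Rescale so that $\lambda_n = 1$. We may assume that each $J_n^A$ converges to a compact interval $J^A$.

By $(\ref{sum})$, $(\ref{frame})$ and $(\ref{orth})$,
$$(T_n^j)^{-1} u_n \to W^{j,A} \qquad \text{in } L^{q/2}_{loc}$$
for times in the interior of $J^A$. The weak limit of the potentials in the frame $T_n^j$ is thus $1_{J^A} |W^{j,A}|^{4/d}$. So $W^{j,A}$ solves $(\ref{nls})$ on $J^A$, and $W^{j,A} = U^j$ there.

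Put $I = \bigcup_A J^A$. Applying $(\ref{visible})$ to consecutive subintervals shows that $U^j$ has infinite scattering size on both halves of $I$. Hence $I$ is its maximal interval and $M(\phi^j) \geq \eta_0$. There are therefore finitely many profiles, and $\sum_j M(\phi^j) = m_0$ gives $(\ref{limit})$. Then $(\ref{evolve})$ follows from $(\ref{frame})$.

Finally, any relation $(\ref{limit})$ is itself a profile decomposition, so the argument applies to it. \done

From now on let $\nu \leq m_0/\eta_0$ be the largest number of profiles that occurs in $(\ref{limit})$, over all minimizing sequences. Let $\mathcal C \subset (L^2)^\nu$ be the set of tuples $(\phi^1, \dots, \phi^\nu)$ that occur. Let $\mathbf G \subset G^\nu$ be the group of tuples with a common scale. We let $(\ref{nls})$ act on tuples componentwise.

\begin{lemma}\label{compact}
The set $\mathcal C$ is closed, and invariant under $\mathbf G$ and under the flow. There is a compact set $\mathcal K$ with $\mathcal C = \mathbf G \mathcal K$.
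\end{lemma}

\pf Invariance under $\mathbf G$ and under permutations is clear. Invariance under the flow follows from $(\ref{evolve})$, on replacing $t_n$ by $t_n + \lambda_n^2 t$.

Fix an injective compact operator $\mathcal T$ on $L^2$, and let $\phi_k \in \mathcal C$. From the minimizing sequence that produces $\phi_k$, select one term with a very large index. In this way we obtain a minimizing sequence with $v_k(t_k) = \sum_j g_k^j \phi_k^j + o(1)$ and
\begin{equation}\label{separate}
\sup_{h \in G} \min\big( \|\mathcal T h g_k^j \phi_k^j\|_2, \|\mathcal T h g_k^{j'} \phi_k^{j'}\|_2 \big) \leq 1/k \qquad (j \neq j').
\end{equation}
The last condition can be met because $\{g : \|\mathcal T g \phi_k^j\|_2 > 1/k\}$ is precompact in $G$.

By lemma $\ref{split}$, along a subsequence $v_k(t_k) = \sum_{i \leq \nu'} h_k^i \psi^i + o(1)$, with $\nu' \leq \nu$. By $(\ref{separate})$, for each $i$ exactly one of the sequences $(h_k^i)^{-1} g_k^j \phi_k^j$ has a nonzero weak limit, and this limit is $\psi^i$. Call its index $j(i)$. Orthogonality gives
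$$\liminf_{k \to \infty} M(\phi_k^j) \geq \sum_{j(i) = j} M(\psi^i).$$
The masses of the $\phi_k^j$ add up to $m_0$, and so do those of the $\psi^i$. Hence $M(\phi_k^j)$ converges to the right side. Since $M(\phi_k^j) \geq \eta_0$, the map $i \mapsto j(i)$ is onto. Thus $\nu' = \nu$, the map is a bijection, and the weak limits are strong.

We have shown that a subsequence of $\phi_k$ converges modulo $\mathbf G$ to an element of $\mathcal C$. As the action is proper, $\mathcal C$ is closed. For small $c > 0$, the set $\mathcal K = \{\phi \in \mathcal C : \min_j \|\mathcal T \phi^j\|_2 \geq c\}$ meets every orbit and is compact. \done

\noindent \textbf{Chains.} There is $\tau > 0$ such that the solutions with data in $\mathcal K$ exist on $[0,\tau]$, where they form a compact subset of $(C_t L^2_x \cap L^q_{t,x})^\nu$. A \emph{chain} for a solution $\mathbf U$ with values in $\mathcal C$ is a sequence of times $t_n$ and elements $\mathbf g_n \in \mathbf G$, of scale $1/N_n$, such that
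$$\mathbf g_n^{-1} \mathbf U(t_n) \in \mathcal K, \qquad t_{n+1} = t_n + \tau N_n^{-2}.$$
Because the action is proper, the position $x_n$ and frequency $\xi_n$ of each component satisfy
\begin{equation}\label{steps}
N_{n+1} \sim N_n, \quad |\xi_{n+1} - \xi_n| \lesssim N_n, \quad |x_{n+1} - x_n - 2\xi_n(t_{n+1} - t_n)| \lesssim N_n^{-1}.
\end{equation}
Chains indexed by $n \geq 0$ exist by induction. Given a sequence of chains and a choice of origin in each, we may normalize so that $t = 0$ and $\mathbf g = 1$ at the origin. By $(\ref{steps})$ a subsequence then converges to a chain. In particular there are chains indexed by $\mathbf Z$. Each \emph{step} $I_n = [t_n, t_{n+1}]$ carries scattering size $\sim 1$, so the steps of such a chain exhaust the maximal interval.

\begin{definition}\label{ap}
A maximal solution $u$ is \emph{almost periodic} if its maximal interval is a union of steps $I_n = [t_n, t_n + \tau N_n^{-2}]$, $n \in \mathbf Z$, with elements $g_n \in G$ of scale $1/N_n$ satisfying $(\ref{steps})$, such that the restrictions of $T_{g_n,t_n}^{-1} u$ to $[0,\tau]$ lie in a compact subset of $(C_t L^2_x \cap L^q_{t,x}) \setminus \{0\}$.
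\end{definition}

Each component of a solution with a chain is almost periodic. The notion is preserved by the symmetries and by time reversal.

\begin{lemma}\label{dichotomy}
Let $\mathcal C' \subset \mathcal C$ be nonempty, closed, and invariant under $\mathbf G$ and the flow. Then some solution in $\mathcal C'$ has a chain for which either $\sup_n N_n < \infty$ or, possibly after time reversal,
\begin{equation}\label{selfsimilar}
N_n \lesssim e^{-\alpha(n - n')} N_{n'} \qquad \text{for some } \alpha > 0 \text{ and all } n \geq n'.
\end{equation}
\end{lemma}

\pf Take any chain in $\mathcal C'$. Suppose that for every $m$ there is an $n$ with $N_{n'} \leq 2N_n$ for all $|n' - n| \leq m$. Recentering at these indices and taking a limit gives the first alternative.

Otherwise there are $m$ and indices $n_k$ with $|n_{k+1} - n_k| \leq m$ and $N_{n_{k+1}} > 2N_{n_k}$. The $n_k$ are distinct and have bounded increments, so they tend to $+\infty$ or to $-\infty$. By symmetry assume the latter. If $n' \leq n \leq n_0$, the sequence $n_k$ passes within $m$ of $n$. It later passes within $m$ of $n'$, after at least $(n - n')/m - 2$ further terms. This gives $(\ref{selfsimilar})$ for $n \leq n_0$. Recenter at indices tending to $-\infty$ and take a limit. $\Box$

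\section{A long time estimate}

In $\S\S 4$--$6$, $u$ is an almost periodic solution and constants may depend on $u$. On $I_n$, let $\xi(t)$ and $\log N(t)$ be affine interpolations of $\xi_n$ and $\log N_n$, and put $x(t) = x_n + 2\xi_n(t - t_n)$. A \emph{block} $J$ is a finite union of consecutive steps. We set
$$K(J) = \sum_{I_n \subset J} N_n \sim \int_J N(t)^3 dt, \qquad \text{so that} \qquad \int_J |\xi'(t)| \, dt \lesssim K(J).$$
Write $V = |u|^{4/d}$ and $V_y(t,x) = V(t, x + y)$, and define
$$w_y(t,x) = e^{-iy \cdot \xi(t)} u(t, x + y) - u(t,x),$$
$$\|f\|_X = \sup_{z \in \R^d} \|V_z^{1/2} f\|_{L^2(J \times \R^d)}, \qquad Z(J,y) = \|w_y\|_X^2.$$
The norm $X$ is translation invariant, and $Z$ is subadditive in $J$. These quantities are unchanged by Galilean transformations. By compactness there is a bounded nondecreasing function $\omega$ with $\omega(0+) = 0$ such that
\begin{equation}\label{onestep}
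\sup_{t \in I_n} \|w_y(t)\|_2^2 + Z(I_n, y) \leq \omega(N_n |y|).
\end{equation}

\begin{theorem}\label{long}
For every block $J$ and every $y \in \R^d$,
$$Z(J,y) + \sup_{t \in J} \|w_y(t)\|_2^2 \lesssim \inf_{t \in J} \|w_y(t)\|_2^2 + |y|^2 K(J)^2.$$
\end{theorem}

We first show how differences control Fourier multipliers. Put $\kappa_\ell(y) = \ell^d \langle \ell y \rangle^{-d-3}$ and
$$\Phi_\ell = \int \kappa_\ell(y) |w_y| \, dy, \quad \Psi_\ell = \int \kappa_\ell(y) (V + V_y) |w_y| \, dy, \quad \mathcal Z_\ell = \int \kappa_\ell(y) Z(J,y) \, dy.$$
The inequalities of Minkowski, Cauchy--Schwarz and Jensen, together with $|w_y|^{4/d} \lesssim V + V_y$, give
\begin{equation}\label{phipsi}
\Phi_\ell^{1 + 4/d} \lesssim \Psi_\ell, \qquad \|\Phi_\ell\|_X^2 + \|\Phi_\ell\|_{L^q(J \times \R^d)}^q + \int_J \int \Phi_\ell \Psi_\ell \lesssim \mathcal Z_\ell.
\end{equation}

\begin{lemma}\label{mult}
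Suppose $|\xi(t)| \leq \ell/4$ on $J$.\vspace{2mm}

1. Let $b_t(\zeta) = c + \tilde b_t(\zeta/\ell)$, with $\tilde b_t$ in a bounded subset of $C_c^\infty$, and suppose $b_t(\xi(t)) = 0$. Then $|b_t(D)u| \lesssim \Phi_\ell$ and $|b_t(D)F(u)| \lesssim \Psi_\ell$.

2. If $W(t,x)$ is real and has spatial spectrum in $|\zeta| \leq \ell/50$, then
$$\int_J \Big| \int W \im\big(\overline{P_{\leq \ell} u} \, P_{\leq \ell} F(u)\big) \, dx \Big| \, dt \lesssim \|W\|_\infty \mathcal Z_\ell.$$
\end{lemma}

\pf Write $b_t(D)f(x) = cf(x) + \int k_t(y) f(x + y) \, dy$, where $|k_t| \lesssim \kappa_\ell$. The condition $b_t(\xi(t)) = 0$ turns this into
$$b_t(D)f(x) = \int k_t(y) e^{iy \cdot \xi(t)} \big(e^{-iy \cdot \xi(t)} f(x + y) - f(x)\big) \, dy.$$
Part 1 follows, since $F$ commutes with phases and $|F(a) - F(b)| \lesssim (|a|^{4/d} + |b|^{4/d})|a - b|$.

For part 2 put $\Pi = P_{\leq \ell}$, $\Pi' = P_{\leq \ell/4}$ and $F = F(u)$. The product $\bar u F$ is real, and $W \Pi' f$ is orthogonal to the range of $1 - \Pi$ for every $f$. So the inner integral equals
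$$-\int W \im\Big( \overline{(\Pi - \Pi')u} \, (1 - \Pi)F + \overline{(1 - \Pi)u} \, (1 - \Pi')F \Big) dx.$$
All four multipliers vanish at $\xi(t)$. Apply part 1 and $(\ref{phipsi})$. \done

\noindent \emph{Proof of theorem $\ref{long}$:} Write $K = K(J)$. The source $h_y = (i\partial_t + \Delta)w_y$ satisfies
\begin{equation}\label{source}
|h_y| \lesssim (V + V_y)|w_y| + |y| |\xi'(t)| |u(t, x + y)|.
\end{equation}
The last term has size $O(|y|K)$ in $L^1_t L^2_x$. Differentiating $\|w_y\|_2^2$ gives
\begin{equation}\label{massw}
\sup_J \|w_y\|_2^2 \lesssim \inf_J \|w_y\|_2^2 + Z(J,y) + |y|^2 K^2.
\end{equation}
It remains to bound $Z$. We choose $\delta$ small, then $\beta \ll \delta^2$, then $\theta$ small depending on both. We prove by induction on the number of steps in $J$ that
\begin{equation}\label{induct}
|y| K(J) \leq \theta \quad \Longrightarrow \quad Z(J,y) \leq \beta.
\end{equation}

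Put $L = K/\theta$, $k = \delta L$ and $\ell = \delta^2 L$. After a Galilean transformation, $|\xi(t)| \lesssim K \ll \ell$ on $J$. For any $y$, a greedy partition splits $J$ into $O(1 + |y|L)$ blocks $J'$. Each is either a single step or a proper subblock with $|y| K(J') \leq \theta$. By $(\ref{onestep})$ and the induction hypothesis,
\begin{equation}\label{crude}
Z(J,y) \lesssim (1 + |y|L)\big(\beta + \omega(|y|K)\big).
\end{equation}
For small $\theta$ this gives $\mathcal Z_k \lesssim \beta/\delta$ and $\mathcal Z_\ell \lesssim \beta/\delta^2 \ll 1$.

Now let $|y| \leq 1/L$. The function $P_{\leq k} w_y$ is obtained from $u$ by the multiplier $\varphi(\zeta/k)(e^{iy \cdot (\zeta - \xi(t))} - 1)$, which has size $k|y|$ and vanishes at $\xi(t)$. By lemma $\ref{mult}$,
\begin{equation}\label{low}
\|P_{\leq k} w_y\|_X^2 \lesssim (k|y|)^2 \mathcal Z_k \lesssim \delta \beta (L|y|)^2.
\end{equation}
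We show below that for any prescribed $\eta > 0$ the parameters can be chosen so that
\begin{equation}\label{high}
\|P_{>k} w_y\|_X \leq \eta \Gamma, \qquad \Gamma = \sup_J \|w_y\|_2 + Z(J,y)^{1/2} + |y|K.
\end{equation}
For small $\eta$, the estimates $(\ref{massw})$, $(\ref{low})$ and $(\ref{high})$ give
$$Z(J,y) \leq C \delta \beta (L|y|)^2 + \inf_J \|w_y\|_2^2 + |y|^2 K^2.$$
The right side is at most $C\delta\beta + \omega(\theta) + \theta^2 \leq \beta$, which closes the induction. The same inequality proves the theorem when $|y|K \leq \theta$. When $|y|K > \theta$ the theorem follows from $(\ref{crude})$.\vspace{4mm}

\noindent \textbf{Proof of $(\ref{high})$ for $d \geq 3$.} The norm of $V^{1/2}$ in $L^\infty_t L^d_x$ is bounded by the mass. So $(\ref{source})$ and the endpoint Strichartz estimate give $\|w_y\|_{L^2_t L_x^{2d/(d-2)}} \lesssim \Gamma$.

Given $\eta_1 > 0$, compactness in $L^2$ provides $A$ such that on every step
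$$V \leq V^1 + A N_n^2 \, 1_{|x - x(t)| \leq A/N_n}, \qquad \|V^1\|_{L^\infty_t L^{d/2}_x} \leq \eta_1.$$
By H\"older's inequality, $V^1$ contributes $O(\eta_1 \Gamma^2)$ to $\|P_{>k} w_y\|_X^2$.

On a single step $\|V^{1/2}\|_{L^{d+2}_{t,x}} \lesssim 1$, so $\|h_y\|_{L^1_t L^2_x + L^{q'}_{t,x}} \lesssim \Gamma$. Apply $(\ref{smoothing})$ and the Christ--Kiselev lemma in the frame with velocity $2\xi_n$, where $P_{>k} w_y$ has frequency at least $k/2$. The second term then contributes $O(A^2 N_n \Gamma^2 / k)$ on $I_n$. Summing over the steps,
$$\|P_{>k} w_y\|_X^2 \lesssim (\eta_1 + A^2 \theta/\delta) \Gamma^2.$$

\noindent \textbf{Proof of $(\ref{high})$ for $d = 1, 2$.} Put $U = P_{\leq \ell} u$. By Bernstein's inequality,
\begin{equation}\label{sigma}
V^{1/2} \lesssim \sigma + \sigma_1, \qquad \sigma = \ell^{1 - d/2} |U|, \qquad \sigma_1 = |P_{>\ell} u|^{2/d}.
\end{equation}
By lemma $\ref{mult}$ and $(\ref{phipsi})$, $\|\sigma_1\|_{L^{d+2}_{t,x}}^{d+2} \lesssim \beta/\delta^2$. Define
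$$\|f\|_Y = \sup_z \|\sigma(t, x + z) f\|_{L^2(J \times \R^d)}.$$
Write $P_{>k}$ as a sum of real multipliers $\Pi$ with uniformly integrable kernels. There are $2d$ of them for each $k' \in \{k, 2k, 4k, \dots\}$, and each is supported in a region $\pm\zeta_i \geq k'/2$, $|\zeta| \leq 4k'$.

Let $\phi$ have frequency support in such a region, say with $\zeta_1 \geq k'/2$, and let $(i\partial_t + \Delta)\phi = h$. We claim that
\begin{equation}\label{bilinear}
\|\phi\|_Y^2 \lesssim \frac{\ell}{k'} \Big( \|\phi\|_{L^\infty_t L^2_x}^2 + \int_J \int |h| |\phi| \Big).
\end{equation}
Fix a real Schwartz function $\psi_0$ on $\R$ with $\psi_0(0) = 1$ and spectrum in $[-\frac{1}{100}, \frac{1}{100}]$. Put $\psi(r) = \psi_0(\ell r)$ and $\Theta(r) = \int_{-\infty}^r \psi^2$, so that $|\Theta| \lesssim 1/\ell$. Consider
$$\mathcal N(t) = \iint \Theta(x_1 + z_1 - x_1') |\phi(t,x)|^2 |U(t,x')|^2 \, dx \, dx'.$$
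Apart from the source terms, $\mathcal N'(t)$ equals
$$2 \iint \psi^2(x_1 + z_1 - x_1') \Big( \im(\bar\phi \partial_1 \phi)(x) |U(x')|^2 - |\phi(x)|^2 \im(\bar U \partial_1 U)(x') \Big) dx \, dx'.$$
We have $\psi^2 \im(\bar f \partial_1 f) = \im(\overline{\psi f} \, \partial_1(\psi f))$. The product $\psi\phi$ has spectrum in $\zeta_1 \geq k'/2 - \ell$, and $\psi U$ has spectrum in $|\zeta| \leq 3\ell$. By Plancherel's theorem the last display is at least $\frac{k'}{2} \iint \psi^2 |\phi|^2 |U|^2$.

The source $h$ contributes $O(\ell^{-1} \int\!\!\int |h||\phi|)$. By part 2 of lemma $\ref{mult}$, the source of $U$ contributes $O(\ell^{-1} \|\phi\|_{L^\infty_t L^2_x}^2 \mathcal Z_\ell)$. Finally, Bernstein's inequality for $\psi U$ gives
$$\sigma(t, x + z)^2 \lesssim \ell^2 \int \psi^2(x_1 + z_1 - x_1') |U(t,x')|^2 \, dx'.$$
Integrating $\mathcal N'$ over $J$ proves $(\ref{bilinear})$.

By $(\ref{source})$ and $(\ref{sigma})$ we can write $h_y = h^1 + h^2$, where
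$$\|h^1\|_{L^1_t L^2_x + L^{q'}_{t,x}} \lesssim \Gamma, \qquad |h^2| \leq \big(\sigma + \sigma(t, x + y)\big) H, \qquad \|H\|_{L^2_{t,x}} \lesssim \Gamma.$$
Use $(\ref{bilinear})$ for free waves, duality, and the Christ--Kiselev lemma. This bounds the Duhamel integral of $\Pi h^2$ in $L^q_{t,x}$ by $C(\ell/k')^{1/2} \Gamma$, which is summable in $k'$. Together with the Strichartz estimate for $h^1$,
$$\|P_{>k} w_y\|_{L^q_{t,x}} + \sup_\Pi \|\Pi w_y\|_{L^q_{t,x}} \lesssim \Gamma.$$
Next apply $(\ref{bilinear})$ to $\phi = \Pi w_y$. Since $Y$ is translation invariant,
$$\|\Pi w_y\|_Y^2 \lesssim \frac{\ell}{k'} \big(\Gamma^2 + \Gamma \|\Pi w_y\|_Y\big).$$
Hence $\|\Pi w_y\|_Y \lesssim (\ell/k')^{1/2} \Gamma$. Summing over $\Pi$ and using $(\ref{sigma})$,
$$\|P_{>k} w_y\|_X \lesssim \big(\delta^{1/2} + (\beta/\delta^2)^{1/(d+2)}\big) \Gamma.$$
This proves $(\ref{high})$, and the theorem. $\Box$

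\section{$\int N(t)^3 dt < \infty$}

For $0 \neq f \in H^1$ put
$$E_0(f) = \min_{\eta \in \R^d} E(e^{-ix \cdot \eta} f) = E(f) - \frac{|P(f)|^2}{2M(f)}.$$
This quantity is conserved, and its sign is invariant under $G$.

\begin{lemma}\label{cascade}
If $\sum_{n \geq 0} N_n < \infty$, then $u(t) \in H^1$, $E_0(u) = 0$, and
\begin{equation}\label{gradient}
\|(\nabla - i\xi(t))u(t)\|_2 \lesssim \sum_{n' \geq n} N_{n'} \qquad \text{for } t \in I_n.
\end{equation}
\end{lemma}

\pf Apply theorem $\ref{long}$ to blocks that begin with $I_n$ and extend further and further forward. Since $N_{n'} \to 0$, $(\ref{onestep})$ shows that the infimum in the theorem tends to zero. Thus $\|w_y(t)\|_2 \lesssim |y| \sum_{n' \geq n} N_{n'}$ for all $y$, which is $(\ref{gradient})$. By the Gagliardo--Nirenberg inequality $E_0(u(t_n)) \to 0$, and $E_0$ is conserved. \done

\begin{theorem}\label{noself}
No almost periodic solution satisfies $(\ref{selfsimilar})$.
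\end{theorem}

\pf Under $(\ref{selfsimilar})$ the lengths of the steps grow geometrically. After a time translation the maximal interval is $(0,\infty)$ and $N(t) \sim t^{-1/2}$. Also $\sum_{n' \geq n} N_{n'} \lesssim N_n$. By $(\ref{steps})$ and a Galilean transformation we may assume $|\xi_n| \lesssim N_n$. Lemma $\ref{cascade}$ then gives $\|\nabla u(t)\|_2 \lesssim t^{-1/2}$.

By $(\ref{steps})$, $|x_{n+1} - x_n| \lesssim N_n^{-1}$, so $x(t)$ has a limit as $t \to 0$. We take this limit to be $0$. Let $\phi_R = \min(|x|, R)$. Then $\|\phi_R u(t)\|_2 \to 0$ as $t \to 0$, and $|\frac{d}{dt} \|\phi_R u\|_2| \leq 2\|\nabla u\|_2$. Letting $R \to \infty$ gives $\|xu(t)\|_2 \lesssim t^{1/2}$.

The pseudoconformal transform
$$\tilde u(s,x) = (1 - s)^{-d/2} e^{-i|x|^2/(4(1-s))} \, u\Big(\frac{s}{1-s}, \frac{x}{1-s}\Big)$$
solves $(\ref{nls})$ on $(0,1)$ and satisfies
$$\|x\tilde u(s)\|_2^2 \lesssim s(1-s), \qquad \|\nabla \tilde u(s)\|_2^2 \lesssim \frac{1}{s(1-s)}.$$
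Apply the Gagliardo--Nirenberg inequality to $\tilde u$ cut off away from the origin. For each $r > 0$ it gives
$$\int_0^1 \int_{|x| > r} |\tilde u|^q \, dx \, ds \lesssim_r \int_0^1 (s(1-s))^{2/d - 1} ds < \infty.$$

Suppose that $r > 0$ and that the $L^q$ norm of $\tilde u$ on $(0,1) \times \{x_1 > r\}$ is below a small absolute constant. Let $r' > r$, and let $\chi(x_1)$ be smooth, zero for $x_1 \leq r$ and one for $x_1 \geq r'$. The function $f = \chi \tilde u$ lies in $C([0,1]; L^2) \cap L^q_{t,x}$ and vanishes at $s = 0$ and $s = 1$. It satisfies
$$(i\partial_s + \Delta)f = -|\tilde u|^{4/d} f + [\Delta, \chi]\tilde u.$$
The commutator lies in $L^1_s L^2_x$ and is supported in $x_1 \leq r'$. The weight in theorem $\ref{carleman}$ is bounded, so we can absorb the potential term and obtain $\|e^{\beta\varpi_\lambda(x_1)} f\|_q \lesssim e^{\beta r'}$. Let $\lambda \to \infty$, then $\beta \to \infty$, then $r' \to r$. We conclude that $\tilde u = 0$ for $x_1 > r$.

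The smallness assumption holds for large $r$. If $\tilde u$ vanishes for $x_1 > r_*$ with $r_* > 0$, it also holds for some $r < r_*$. Therefore $\tilde u = 0$ for $x_1 > 0$. The same argument applies to $x_1 < 0$, so $u = 0$. This is a contradiction. $\Box$

\section{Interaction Morawetz estimate}

In this section $\sup_n N_n < \infty$. Let $g(t) \in G$ have scale $1/N(t)$, position $x(t)$ and frequency $\xi(t)$. The closure $\mathcal K_u$ of $\{g(t)^{-1} u(t)\}$ is a compact subset of $L^2 \setminus \{0\}$.

\begin{lemma}\label{closed}
Let $f_n \in H^1$ converge in $L^2$ to $\phi \neq 0$. Suppose that for some $\eta_n \in \R^d$ and $c_n \to 0$,
$$(1 - c_n) \|(\nabla - i\eta_n) f_n\|_2^2 \leq \frac{d}{d+2} \|f_n\|_q^q + c_n.$$
Then $f_n$ is bounded in $H^1$, $\phi \in H^1$, and $E_0(\phi) \leq 0$.
\end{lemma}

\pf For $\lambda > 0$, the Gagliardo--Nirenberg and diamagnetic inequalities give
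$$\|f_n\|_q^q \lesssim \lambda^{q-2} \|f_n\|_2^2 + \|(|f_n| - \lambda)_+\|_2^{4/d} \|(\nabla - i\eta_n) f_n\|_2^2.$$
For large $\lambda$ the coefficient of the last term is small, uniformly in $n$. So $\|(\nabla - i\eta_n) f_n\|_2$ is bounded. Since $f_n \to \phi \neq 0$, $\eta_n$ is bounded too. Thus $f_n \to \phi$ weakly in $H^1$ and strongly in $L^q$. The conclusion follows by lower semicontinuity. \done

\noindent \textbf{Smoothing $N(t)$.} Let $s$ be the time variable that equals $n$ at $t_n$ and is affine on each step. Then $ds \sim N^2 dt$, and $\log N$ is Lipschitz in $s$. For $m \geq 1$ put
$$\tilde N(s) = \max_{0 \leq r \leq m} \ \min_{0 \leq r' \leq m} N(s - r + r').$$

\begin{lemma}\label{tilde}
With constants independent of $m$, $\log \tilde N$ is Lipschitz in $s$, and
$$e^{-Cm} N \leq \tilde N \leq N, \qquad \Big|\frac{d\tilde N}{dt}\Big| \lesssim \tilde N^3, \qquad \int_0^n \Big|\frac{d\tilde N}{ds}\Big| \, ds \lesssim 1 + \frac1m \int_0^n \tilde N \, ds.$$
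\end{lemma}

\pf The Lipschitz bound and the first estimate are immediate. The set $\{\tilde N > \lambda\}$ is the union of those components of $\{N > \lambda\}$ that are longer than $m$. Hence $\tilde N$ is locally constant where $\tilde N < N$, which gives the second estimate. Also, $\{\tilde N > \lambda\}$ has at most $2 + \frac2m |\{\tilde N > \lambda\} \cap [0,n]|$ boundary points in $(0,n)$. Integrating over $0 < \lambda < \sup N$ gives the third estimate. \done

\noindent \textbf{The identity.} Let $iv_t + \Delta v + F(v) = e$, and put $\rho = |v|^2$ and $j = \im(\bar v \nabla v)$. Then
$$\partial_t \rho = -2\nabla \cdot j + 2\im(\bar v e),$$
$$\partial_t j = -2\nabla \cdot \re(\nabla \bar v \otimes \nabla v) + \tfrac12 \nabla\Delta\rho + \tfrac{2}{d+2} \nabla |v|^q + \re(\bar e \nabla v - \bar v \nabla e).$$
For a Lipschitz function $h(t) > 0$ put
$$a(t,x) = \frac{hx}{\langle hx \rangle}, \qquad \mathcal M(t) = \iint a(t, x - y) \cdot j(x) \rho(y) \, dx \, dy.$$
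The matrix $H = \nabla a$ is symmetric, and $h\langle hx \rangle^{-3} \leq H \leq h$. The vector $x$ is an eigenvector with eigenvalue $h\langle hx \rangle^{-3}$, and $\partial_t a = \frac{h'}{h} Hx$.

For a unit vector $b$ define
$$\mathcal G(b) = |b \cdot \nabla v(x)|^2 \rho(y) + |b \cdot \nabla v(y)|^2 \rho(x) - 2\,(b \cdot j(x))(b \cdot j(y)).$$
Since $|b \cdot j|^2 \leq \rho |b \cdot \nabla v|^2$, we have $\mathcal G \geq 0$ and
\begin{equation}\label{cs}
\big|b \cdot \big(j(x)\rho(y) - j(y)\rho(x)\big)\big|^2 \leq \rho(x)\rho(y) \mathcal G(b).
\end{equation}
Regard $\mathcal G$ as a quadratic form, and put $\mathcal D = \iint \tr(H(x - y)\mathcal G) \, dx \, dy \geq 0$. Integration by parts gives
\begin{equation}\label{identity}
\begin{aligned}
\mathcal M' = \mathcal D &- \frac{2}{d+2} \iint \tr H(x - y) |v(x)|^q \rho(y) + O(h^3) \\
&+ \iint \partial_t a(x - y) \cdot j(x) \rho(y) + \mathcal E.
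\end{aligned}
\end{equation}
Here, with $W = a * \rho$ and $\tilde W(y) = \int a(x - y) \cdot j(x) \, dx$,
$$\mathcal E = \int 2W \cdot \re(\bar e \nabla v) + (\nabla \cdot W) \re(\bar v e) + 2\tilde W \im(\bar v e).$$
Antisymmetrize the term with $\partial_t a$ and use $(\ref{cs})$ with $b = \frac{x - y}{|x - y|}$. For any $\epsilon > 0$, this bounds the term by
\begin{equation}\label{timeterm}
\epsilon \mathcal D + C\epsilon^{-1} (h')^2 / h^3.
\end{equation}

\begin{theorem}\label{morawetz}
If $\sup_n N_n < \infty$ and $\sum_{n \geq 0} N_n = \infty$, then $\mathcal K_u$ contains a function $\phi \in H^1$ with $E_0(\phi) \leq 0$.
\end{theorem}

\pf Suppose not. By lemma $\ref{closed}$ there is $c \in (0,1)$ such that
\begin{equation}\label{coercive}
(1 - c) \|(\nabla - i\eta) f\|_2^2 - \frac{d}{d+2} \|f\|_q^q \geq c
\end{equation}
for all $\eta \in \R^d$ and all $f \in H^1$ within $L^2$ distance $c$ of $\mathcal K_u$. Put $\epsilon = c/10$. We will choose large constants $A$, $R$, $m$, $\Lambda$ in this order.

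Assume $\xi_0 = 0$. Let $J = [t_0, t_n]$, $K = K(J)$ and $L = \Lambda K$, so that $|\xi(t)| \leq L/4$ on $J$. Below, $o(\cdot)$ refers to $n \to \infty$ with the four constants fixed. We apply $(\ref{identity})$ with
$$v = P_{\leq L} u, \qquad e = F(v) - P_{\leq L} F(u), \qquad h = \tilde N / R.$$
Since $N$ is bounded and $L \to \infty$, compactness gives the following, uniformly over the steps in $J$:
\begin{equation}\label{little}
\|u - v\|_{L^\infty_t L^2_x \cap L^q_{t,x}} + \|e\|_{L^{q'}_{t,x}} = o(1), \qquad \|(\nabla - i\xi(t))v\|_{L^\infty_t L^2_x} = o(K).
\end{equation}
As $a$ is odd, $j$ may be replaced by $j - \xi(t)\rho$ in $\mathcal M$. Hence $\sup_J |\mathcal M| = o(K)$.\vspace{4mm}

\noindent \textbf{The truncation error.} By theorem $\ref{long}$ and $(\ref{onestep})$, $\mathcal Z_L \lesssim \Lambda^{-2} + o(1)$. By lemma $\ref{mult}$ and $(\ref{phipsi})$,
$$|e| \lesssim V|u - v| + |u - v|^{1 + 4/d} + |P_{>L} F(u)| \lesssim \Psi_L, \qquad |(\nabla - i\xi(t))v| \lesssim L\Phi_L.$$
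Put $W^* = \tilde W + \xi(t) \cdot W$. Then
$$\mathcal E = \int 2W \cdot \re\big(\bar e (\nabla - i\xi(t))v\big) + (\nabla \cdot W) \re(\bar v e) + 2W^* \im(\bar v e),$$
where $|W| \lesssim 1$, $|\nabla W| \lesssim h$, $|W^*| \lesssim L$ and $|\nabla W^*| \lesssim hL$.

The first term integrates over $J$ to $O(L\mathcal Z_L)$. In the third term replace $W^*$ by $P_{\leq L/100} W^*$, which changes it by $O(h)$ pointwise. Since $\im(\bar v e) = -\im(\bar v P_{\leq L} F(u))$, part 2 of lemma $\ref{mult}$ bounds the result by $O(L\mathcal Z_L)$. What remains is $O(\int_J h \int |e||v|)$, which is $o(K)$ by $(\ref{little})$. Therefore
\begin{equation}\label{error}
\int_J |\mathcal E| \, dt \lesssim K/\Lambda + o(K).
\end{equation}

\noindent \textbf{The main terms.} Let $B$ be the ball with center $x(t)$ and radius $2A/N(t)$, and let $\chi = \varphi(N(t)(x - x(t))/A)$. For $A$ and $n$ large, $\int_B \rho \geq (1 - \epsilon)M(u)$, and $g(t)^{-1}(\chi v)$ lies within $c$ of $\mathcal K_u$. For $R$ large, $H(x - y) \geq (1 - \epsilon)h$ on $B \times B$, because $\tilde N \leq N$. Moreover,
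$$\iint_{B \times B} \tr \mathcal G = 2 \Big(\int_B \rho\Big) \mathcal Q, \qquad \mathcal Q = \min_{\eta \in \R^d} \int_B |(\nabla - i\eta)v|^2.$$
Using $\mathcal G \geq 0$ outside $B \times B$, $\tr H \leq dh$, and $(\ref{timeterm})$, we obtain
$$\mathcal M' \geq 2M(u) h \Big[(1 - 3\epsilon)\mathcal Q - \frac{d}{d+2} \|v\|_q^q\Big] - Ch^3 - C\frac{(h')^2}{h^3} - |\mathcal E|.$$
For the minimizing $\eta$,
$$\|(\nabla - i\eta)(\chi v)\|_2^2 \leq (1 + \epsilon)\mathcal Q + CN^2/A^2.$$
By $(\ref{coercive})$ and scaling, for large $A$ the bracket is at least
$$\frac c2 N^2 - \int (1 - \chi^q)|v|^q \, dx.$$
By compactness and $(\ref{little})$, the integral of the last term over any step is as small as we like when $A$ and $n$ are large. On each step $h$ is comparable to a constant.

Put $\tilde K = \int_0^n \tilde N \, ds$. By lemma $\ref{tilde}$, $\tilde K \gtrsim e^{-Cm} K$ and $(h')^2/h^3 \lesssim R|d\tilde N/dt|$. Integrating over $J$ and using $(\ref{error})$,
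$$o(K) \geq \Big(\frac{c_1}{R} - \frac{C}{R^3} - \frac{CR}{m}\Big) \tilde K - CR - \frac{CK}{\Lambda},$$
where $c_1 > 0$ and $C$ do not depend on $R$, $m$ or $\Lambda$. Choose $R$, then $m$, then $\Lambda$ large. The right side is then at least a positive multiple of $K$ for large $n$. This is a contradiction. \done

\begin{lemma}\label{zero}
Suppose $\sup_n N_n < \infty$, $u(t) \in H^1$, $P(u) = 0$ and $E(u) \leq 0$. Then $u$ is a bubble.
\end{lemma}

\pf The steps have length $\gtrsim 1$, so $u$ is global. By lemma $\ref{closed}$, $g(t)^{-1} u(t)$ is bounded in $H^1$. Since $P(u) = 0$,
$$\|\nabla u\|_2^2 + |\xi(t)|^2 M(u) = \|(\nabla - i\xi(t))u\|_2^2 \lesssim N(t)^2.$$
So we may take $\xi(t) = 0$ without losing compactness. It remains to show that $E(u) = 0$.

Suppose $E(u) < 0$. Then $|E(u)| \lesssim N(t)^2$, so $N(t) \sim 1$. The functions $u(t, x(t) + \cdot)$ therefore form a precompact set in $L^2 \cap L^q$. Apply $(\ref{identity})$ with $v = u$, $e = 0$ and a constant $h$. It holds for $H^1$ solutions by the usual regularization. We have $\mathcal D \leq 2hM(u)\|\nabla u\|_2^2$. By compactness, uniformly in $t$ as $h \to 0$,
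$$\iint \tr H(x - y) |u(x)|^q \rho(y) = dh\big(M(u)\|u\|_q^q + o(1)\big).$$
Hence $\mathcal M' \leq h(4M(u)E(u) + o(1))$. For small $h$ this is a negative constant, although $\mathcal M$ is bounded on $\R$. This is a contradiction. $\Box$

\section{Proof of Theorem $\ref{main}$}

Put $\mathcal C_0 = \mathcal C$, and for $1 \leq j \leq \nu$ put
$$\mathcal C_j = \{\phi \in \mathcal C_{j-1} : \phi^j \in H^1, \ E_0(\phi^j) \leq 0\}.$$
These sets are invariant under $\mathbf G$ and the flow. They are closed by lemma $\ref{closed}$.

We show by induction that they are nonempty. Apply lemma $\ref{dichotomy}$ to $\mathcal C_{j-1}$. By theorem $\ref{noself}$ we obtain a solution $\mathbf U$ with a chain for which $\sup_n N_n < \infty$. If $\sum_{n \geq 0} N_n < \infty$, then $\mathbf U(t) \in \mathcal C_j$ by lemma $\ref{cascade}$. Otherwise apply theorem $\ref{morawetz}$ to the $j$-th component. It gives a sequence of times along which this component, after normalization, converges to an $H^1$ function with $E_0 \leq 0$. Along a subsequence the whole normalized tuple converges, and its limit lies in $\mathcal C_j$.

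Now apply lemma $\ref{dichotomy}$ and theorem $\ref{noself}$ to $\mathcal C_\nu$. We obtain a solution $(U^1, \dots, U^\nu)$ in $\mathcal C_\nu$ with $\sup_n N_n < \infty$. The group $\mathbf G$ contains independent Galilean transformations of the components, so we may assume $P(U^j) = 0$ for every $j$. By lemma $\ref{zero}$, each $U^j$ is a bubble.

By the definition of $\mathcal C$, there is a minimizing sequence that satisfies $(\ref{limit})$ with $\phi^j = U^j(0)$. After passing to a subsequence, its solutions form a subsequence of the original one. Properties 1 and 2 follow from lemma $\ref{split}$ and $m_0 \leq M$. The maximal interval of the $U^j$ is $\R$, so property 4 follows from $(\ref{evolve})$ and $\|u_n - v_n\|_{L^q(J_n \times \R^d)} \to 0$.

By $(\ref{resolution})$ and $(\ref{orth})$, $T_{g_n^j, t_n}^{-1} u_n \to U^j$ in $L^1_{loc}(\R^{1+d})$. These functions solve $(\ref{nls})$ and are bounded in $L^\infty_t L^2_x \cap L^q_{t,x}$ on bounded time intervals. They are therefore equicontinuous in time as distributions. This gives property 3 and completes the proof. \done

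\noindent \emph{Proof of corollary $\ref{single}$:} If $u$ does not scatter forward, choose compact intervals $I_n \subset [0, T_+)$ whose left endpoints tend to $T_+$ and for which $S_{I_n}(u) \geq n$. Apply theorem $\ref{main}$. The bounds on $\lambda_n$ hold because, for every $R$, $I_n(R) \subset [0, T_+)$ for large $n$. \done

\noindent \emph{Proof of corollary $\ref{uniform}$:} Otherwise there is a sequence of counterexamples with $S_{I_n}(u_n) \to \infty$, and we may take the $I_n$ compact. Apply theorem $\ref{main}$. Since $U^1$ has infinite scattering size, there is $R'$ with $S_{[-R',R']}(U^1) > R$. By $(\ref{resolution})$ and $(\ref{orth})$, the interval $I_n(R')$ has the required properties for large $n$. This is a contradiction. $\Box$

\begin{thebibliography}{99}

\bibitem{BV} P. B\'egout and A. Vargas, Mass concentration phenomena for the $L^2$-critical nonlinear Schr\"odinger equation, \emph{Trans. Amer. Math. Soc.} 359 (2007).

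\bibitem{CK} R. Carles and S. Keraani, On the role of quadratic oscillations in nonlinear Schr\"odinger equations II. The $L^2$-critical case, \emph{Trans. Amer. Math. Soc.} 359 (2007).

\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes 10, 2003.

\bibitem{CW} T. Cazenave and F. Weissler, The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$, \emph{Nonlinear Anal.} 14 (1990).

\bibitem{ChK} M. Christ and A. Kiselev, Maximal functions associated to filtrations, \emph{J. Funct. Anal.} 179 (2001).

\bibitem{CS} P. Constantin and J.-C. Saut, Local smoothing properties of dispersive equations, \emph{J. Amer. Math. Soc.} 1 (1988).

\bibitem{D1} B. Dodson, Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state, \emph{Adv. Math.} 285 (2015).

\bibitem{D2} B. Dodson, Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schr\"odinger equation: $d \geq 3$, \emph{J. Amer. Math. Soc.} 25 (2012); $d = 2$, \emph{Duke Math. J.} 165 (2016); $d = 1$, \emph{Amer. J. Math.} 138 (2016).

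\bibitem{D5} B. Dodson, The $L^2$ sequential convergence of a solution to the mass-critical NLS above the ground state, arXiv:2101.09172; for $d = 1$, arXiv:2011.02569.

\bibitem{D6} B. Dodson, A determination of the blowup solutions to the focusing NLS with mass equal to the mass of the soliton, arXiv:2106.02723, and the one dimensional paper cited there.

\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, Profiles for bounded solutions of dispersive equations, with applications to energy-critical wave and Schr\"odinger equations, \emph{Commun. Pure Appl. Anal.} 14 (2015).

\bibitem{Fan} C. Fan, The $L^2$ weak sequential convergence of radial focusing mass critical NLS solutions with mass above the ground state, \emph{Int. Math. Res. Not.} (2021).

\bibitem{IK} A. Ionescu and C. Kenig, $L^p$ Carleman inequalities and uniqueness of solutions of nonlinear Schr\"odinger equations, \emph{Acta Math.} 193 (2004).

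\bibitem{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, \emph{Amer. J. Math.} 120 (1998).

\bibitem{KM} C. Kenig and F. Merle, Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case, \emph{Invent. Math.} 166 (2006).

\bibitem{KTV} R. Killip, T. Tao and M. Visan, The cubic nonlinear Schr\"odinger equation in two dimensions with radial data, \emph{J. Eur. Math. Soc.} 11 (2009).

\bibitem{KVZ} R. Killip, M. Visan and X. Zhang, The mass-critical nonlinear Schr\"odinger equation with radial data in dimensions three and higher, \emph{Anal. PDE} 1 (2008).

\bibitem{KK} B. Kwak and S. Kwon, A universal bound on the blow-up rate for the focusing mass-critical nonlinear Schr\"odinger equation, arXiv:2602.21968.

\bibitem{M} F. Merle, Determination of blow-up solutions with minimal mass for nonlinear Schr\"odinger equations with critical power, \emph{Duke Math. J.} 69 (1993).

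\bibitem{MR} F. Merle and P. Rapha\"el, On universality of blow-up profile for $L^2$ critical nonlinear Schr\"odinger equation, \emph{Invent. Math.} 156 (2004).

\bibitem{MV} F. Merle and L. Vega, Compactness at blow-up time for $L^2$ solutions of the critical nonlinear Schr\"odinger equation in 2D, \emph{Int. Math. Res. Not.} (1998).

\bibitem{PV} F. Planchon and L. Vega, Bilinear virial identities and applications, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009).

\bibitem{TVZ} T. Tao, M. Visan and X. Zhang, Minimal-mass blowup solutions of the mass-critical NLS, \emph{Forum Math.} 20 (2008).

\bibitem{Wa} J. Wang, A new proof of global well-posedness for the mass-critical nonlinear Schr\"odinger equation and its extension to Hamiltonian systems, arXiv:2611.41180.

\bibitem{W} M. Weinstein, Nonlinear Schr\"odinger equations and sharp interpolation estimates, \emph{Comm. Math. Phys.} 87 (1983).

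\end{thebibliography}

\end{document}
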